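\documentclass{amsart}
\usepackage{amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\ep}{\varepsilon}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Nonexistence of an effective equation]{The nonexistence of an effective equation for mean curvature flow in three-dimensional periodic media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The gradient flow of a periodic surface energy is expected to converge, in the parabolic scaling, to an anisotropic curvature flow determined by the effective surface tension and mobility. We show that this is false in three dimensions. For a generic coefficient close to $1$ in a Banach space of $C^{2,\alpha}$ functions, no well-posed equation describes the limit. Saddle-shaped interfaces and all cylinders with rational axes are pinned, while, along a sequence of scales, spheres and a cylinder with an irrational axis disappear in finite time. The proof combines a speed bound in terms of the cell problem, a random construction that destroys mobility along great circles of directions, and a KAM theorem that needs smallness of slightly more than three derivatives in $L^1$.
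\end{abstract}

\maketitle

\section{Introduction}

\subsection{The homogenization problem}
Let $a$ be a positive $\Z^d$-periodic function. The $L^2$ gradient flow of the energy $\int_{\partial S}a(x/\ep)\,d\mathcal H^{d-1}$ has normal velocity $V=-a(x/\ep)\kappa-\ep^{-1}Da(x/\ep)\cdot n$. Its level set form is
\begin{equation}\label{e.flow}
u^\ep_t=|Du^\ep|\div\Big(a(\tfrac x\ep)\frac{Du^\ep}{|Du^\ep|}\Big)\quad\text{in }\R^d\times(0,\infty),\qquad u^\ep(\cdot,0)=u_0 .
\end{equation}
When $a\in C^2$, this problem has a unique viscosity solution for every $u_0\in BUC(\R^d)$. As explained by Feldman and Morfe \cite{FM}, the expected limit as $\ep\to0$ is
\begin{equation}\label{e.einstein}
V=-\mu(n)\div_{\partial S}D\sigma(n),
\end{equation}
where $\sigma$ is the effective surface tension and $\mu$ is the mobility. This is the Einstein relation for interfaces \cite{Spohn}. It is shown in \cite{FM} that $\sigma$ can have corners at every rational direction, and that $\mu$ can vanish identically when $d=2$. Neither phenomenon rules out \eqref{e.einstein}. Curvature flows with arbitrary convex surface tensions are well posed when the mobility is a norm \cite{CMNP}, and a completely pinned medium homogenizes to $V=0$.

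We prove that, in general, there is no effective equation. From now on $d=3$. Let $X$ be the closure of $C^\infty(\T^3)$ in the norm
\[
\|a\|_X=\|a\|_{C^{2,1/100}(\T^3)}+\|a\|_{W^{31/10,\,1}(\T^3)},
\]
and let $X_+=\{a\in X:\frac12<a<2\}$. The exponents have not been optimized.

\begin{theorem}\label{t.main}
There are an open ball $\mathcal U\subset X_+$ centered at $1$ and a dense $G_\delta$ set $\mathcal G\subset\mathcal U$ with the following property. If $a\in\mathcal G$, then no map $u_0\mapsto\bar u[u_0]$ from bounded Lipschitz functions to $L^1_{\rm loc}(\R^3\times[0,\infty))$ satisfies both of these conditions:
\begin{itemize}
\item[(a)] $u^\ep\to\bar u[u_0]$ in $L^1_{\rm loc}$ for every $u_0$.
\item[(b)] $\bar u[u_0^k]\to\bar u[u_0]$ in $L^1_{\rm loc}$ whenever $(u_0^k)$ is bounded in $W^{1,\infty}(\R^3)$ and converges locally uniformly to $u_0$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{c.main}
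Let $a\in\mathcal G$. Let $\bar F$ be a locally bounded, possibly discontinuous operator such that bounded continuous viscosity solutions of $u_t=\bar F(Du,D^2u)$ are determined by their initial data. Then there is a bounded Lipschitz $u_0$ for which $u^\ep$ does not converge in $L^1_{\rm loc}$ to such a solution with datum $u_0$.
\end{corollary}

Adding dummy variables gives counterexamples in every dimension $d\geq3$. The failure concerns the bulk of the interface, and is not caused by the bubbling described in \cite{FM}. It results from the coexistence of the two phenomena stated next.

\subsection{Pinning of cylinders and saddles}
The first holds generically at any distance from the homogeneous medium.

\begin{theorem}\label{t.pinning}
For every $a$ in a dense $G_\delta$ subset of $X_+$ and every $u_0\in BUC(\R^3)$, the following hold.
\begin{itemize}
\item[(i)] If $u_0$ is constant along lines parallel to some $e\in\Z^3\setminus\{0\}$, then $u^\ep\to u_0$ locally uniformly in $\R^3\times[0,\infty)$.
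\item[(ii)] Suppose that $u_0$ is $C^2$ near $x_0$, that $Du_0(x_0)\neq0$, and that the level set through $x_0$ has negative Gauss curvature there. Then $u^\ep\to u_0$ uniformly in $B_r(x_0)\times[0,r]$ for some $r>0$.
\end{itemize}
\end{theorem}

See Sections \ref{s.speed} and \ref{s.generic} for the proof.

\subsection{Motion of interfaces}
In contrast, weak media do not pin everything.

\begin{theorem}\label{t.motion}
There are an open ball $\mathcal U\subset X_+$ centered at $1$, a line $\ell_*$ through the origin, and a constant $C_*$ with the following properties. Let $r>0$, and let $u_0\in BUC(\R^3)$ be nonnegative and vanish where $\dist(x,\ell_*)\geq r$.
\begin{itemize}
\item[(i)] If $a\in\mathcal U$ is smooth, then $u^\ep(\cdot,t)\equiv0$ for all $t\geq C_*r^2$ and $\ep\leq\ep_0(a)r$.
\item[(ii)] For every $a$ in a dense $G_\delta$ subset of $\mathcal U$, there is a sequence $\ep_j\to0$, depending only on $a$, such that $u^{\ep_j}\to0$ uniformly in $\R^3\times[16C_*r^2,\infty)$.
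\end{itemize}
\end{theorem}

This is proved in Sections \ref{s.kam} and \ref{s.motion}. It applies in particular to compactly supported data. Part (i) shows that complete pinning is not generic among smooth media in the $C^4$ topology, or in any stronger one.

\begin{remark}
The form of \eqref{e.einstein} fails even for compact interfaces. Suppose that the limits obeyed a law $V=-\operatorname{tr}(\bar A(n)\mathrm{II})$ in the viscosity sense, with $\bar A(n)$ a symmetric form on $n^\perp$. Indefinite forms span all symmetric forms, so Theorem \ref{t.pinning}(ii) forces $\bar A$ to vanish at each of its points of continuity. Yet spheres shrink by Theorem \ref{t.motion}(ii).
\end{remark}

\begin{remark}
We do not settle the problem for $C^\infty$ coefficients or for $d=2$. The construction needs both finite smoothness and a direction transverse to the curvature. We also do not decide which of (a) and (b) is responsible for the failure in Theorem \ref{t.main}.
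\end{remark}

\subsection{Literature}
Barles and Souganidis \cite{BS} derived anisotropic curvature flows from periodic Allen--Cahn equations, assuming a smooth family of standing waves. Barles, Cesaroni and Novaga \cite{BCN} and Morfe \cite{M1} treated graphs in laminar media, and \cite{M1} verifies the Einstein relation there. Morfe \cite{M2} homogenized flows in which only the mobility oscillates, and describes the divergence-form problem as largely open. A regime of small heterogeneities with an isotropic limit is studied in \cite{small}. The counterexample of Caffarelli and Monneau \cite{CM} concerns the different problem of forced motion in the hyperbolic scaling. I am not aware of an earlier counterexample to the existence of an effective equation for \eqref{e.flow} in the sense above.

We use the theory of plane-like minimizers and their cell problem from \cite{CdlL,CT,CGN}. Section \ref{s.speed} combines the elliptic regularization of the arrival time \cite{ES} with a lower bound on dissipation in the spirit of \cite{SS}. Destroying a minimal foliation by a localized bump goes back to Bangert \cite{Bangert} and Mather \cite{Mather}. The issue in Section \ref{s.generic} is to do so for most directions on a great circle at once, at small cost in $X$. The regularized hull function and the factorization of its linearized equation in Section \ref{s.kam} are due to Moser \cite{Moser2}. His stability theorem needs far more smoothness than $X$ allows. We replace it with an a priori estimate on second differences, an approach related to those of Herman \cite{Herman} and Katznelson and Ornstein \cite{KO} for twist maps.

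\subsection{Organization of the paper}
Section \ref{s.prelim} collects facts about the cell problem and defines a variational mobility. Section \ref{s.speed} shows that cylinders are pinned when this mobility vanishes almost everywhere on their great circle of normals. Section \ref{s.generic} shows that this is generic. Section \ref{s.kam} constructs smooth minimal foliations. Section \ref{s.motion} bends them into moving barriers and concludes the proofs.

\section{Preliminaries}\label{s.prelim}

\subsection{Viscosity solutions}
We use the standard comparison and stability results for \eqref{e.flow}, in $\R^3$ and in bounded domains; see \cite{Giga}. The equation is invariant under $u\mapsto-u$, nondecreasing changes of $u$, and translations by $\ep\Z^3$. A closed (respectively open) subset of space-time is a subsolution (respectively supersolution) if its indicator function is. Finite intersections of supersolutions are supersolutions.

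\subsection{The cell problem}
For a positive $b\in C(\T^3)$ and $n\in\R^3$, set
\begin{equation}\label{e.cell}
\sigma(n,b)=\min\Big\{\int_{\T^3}b\,|D\xi|\ :\ \xi=n\cdot x+v,\ v\in BV(\T^3)\Big\}.
\end{equation}
The infimum over smooth $v$ is the same. A periodic vector field $z$ is \emph{admissible for $b$} if $\div z=0$ and $|z|\leq b$. We recall the following from \cite{CT,CGN}.
\begin{itemize}
\item $\sigma(\cdot,b)$ is the support function of the symmetric convex body $W(b)=\{\int_{\T^3}z: z\text{ admissible for }b\}$. By mollification, smooth admissible fields give a dense subset of $W(b)$.
\item If $\xi$ is a minimizer, then $v$ is bounded, and every set $E_\theta=\{\xi>\theta\}$ minimizes the surface energy under compact perturbations.
\item If $b\in C^{2,\alpha}$, then $\sigma(\cdot,b)^2$ is strictly convex.
\end{itemize}
We omit $b$ from the notation when $b=a$.

Let $\mathcal M(n,b)$ be the set of measures $|D\xi|$ on $\T^3$ associated with minimizers. It is convex, since equality must hold in the triangle inequality for the average of two minimizers. If $(n_k,b_k)\to(n,b)$ in $\R^3\times C(\T^3)$ and $\nu_k\in\mathcal M(n_k,b_k)$, then a subsequence converges weakly-$*$ to an element of $\mathcal M(n,b)$. This follows from $BV$ compactness, lower semicontinuity on open sets, and convergence of the total energies.

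\subsection{The variational mobility}
For $n\in S^2$, define
\begin{equation}\label{e.mu}
\mu(n,a)=\sup_{\nu\in\mathcal M(n,a)}\Big(\int_{\T^3}\frac{dx}{\rho_\nu}\Big)^{-1},
\end{equation}
where $\rho_\nu$ is the density of the absolutely continuous part of $\nu$. This is the coefficient predicted by formal asymptotics in \eqref{e.einstein}, but we only use the definition. For $a\in X_+$, Jensen's inequality gives $\mu\leq4$.

\begin{lemma}\label{l.minimax}
The supremum in \eqref{e.mu} is attained, and
\[
\mu(n,a)=\inf_f\max_{\nu\in\mathcal M(n,a)}\int f^2\,d\nu,
\]
where $f$ ranges over nonnegative continuous functions on $\T^3$ with mean $1$. In particular, $\mu$ is upper semicontinuous in $(n,a)$.
\end{lemma}

\begin{proof}
For fixed $\nu$ we have $\inf_f\int f^2d\nu=(\int\rho_\nu^{-1})^{-1}$. One inequality is Cauchy--Schwarz. For the other, take $f$ proportional to $(\rho_\nu+\eta)^{-1}$ and zero on a null set carrying the singular part, approximate it in $L^2(\nu+dx)$, and let $\eta\to0$. The remaining assertions follow from Sion's minimax theorem and the compactness above.
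\end{proof}

\begin{lemma}\label{l.foliation}
Let $a\in X_+$ satisfy $\|a\|_{C^2}\leq M$ and $\mu(n,a)\geq1/M$. Let $\nu=|D\xi|$ attain \eqref{e.mu}. The following hold with constants depending only on $M$.
\begin{itemize}
\item[(i)] The surfaces $\partial E_\theta$ foliate $\R^3$. In balls of a fixed radius $r_0<1/2$, the leaves are $C^{2,1/2}$ graphs, and the difference of two graphs has comparable values at all points. The inner normal field $N$ is Lipschitz, and $aN$ is admissible for $a$.
\item[(ii)] If $z$ is Lipschitz and admissible for $a$, and $Y=aN-z$, then
\[
|Y|^2\leq4\,Y\cdot N,\qquad \Delta:=\int Y\cdot N\,d\nu=\sigma(n)-n\cdot\!\int z,\qquad \|Y\|_{L^1}^2\leq4M\Delta .
\]
\item[(iii)] If $(n',a')$ satisfies the same hypotheses, with normal field $N'$, then
\[
\|aN-a'N'\|_{L^1}\leq C\big(|n-n'|+\|a-a'\|_\infty^{1/2}\big).
\]
\end{itemize}
\end{lemma}

\begin{proof}
Since $\rho_\nu>0$ a.e., the level sets of $\xi$ are null, and $\theta\mapsto E_\theta$ is continuous in $L^1_{\rm loc}$. By density estimates, the union of the $\partial E_\theta$ is closed. It carries $\nu$, so it is all of $\R^3$.

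In $\R^3$, a minimizing boundary is a single graph with uniform $C^{2,1/2}$ bounds in a ball of fixed size around each of its points \cite{Maggi}. The difference of two ordered graphs solves a linear elliptic equation with bounded coefficients. By the Harnack inequality and gradient estimates, its $C^1$ norm is bounded by a multiple of its value at any point; compare \cite{Moser1,Solomon}. This gives the assertions about the leaves and $N$. The Euler--Lagrange equation of the leaves is $\div(aN)=0$.

In (ii), the first inequality follows by expanding $|aN-Y|^2\leq a^2$. The identity holds because $D\xi=N\nu$ and $\int z\cdot Dv=0$. The last inequality is Cauchy--Schwarz with weight $\rho_\nu$.

For (iii), we may assume that $\gamma=\|a-a'\|_\infty<1/2$. Put $p=\int aN$ and $p'=\int a'N'$. Apply (ii) to $(n,a)$ with $z=(1-2\gamma)a'N'$, do the same with the roles exchanged, and add. The result is
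\[
\|aN-a'N'\|_{L^1}^2\leq C\big(|p-p'|\,|n-n'|+\gamma\big).
\]
Since $|p-p'|\leq\|aN-a'N'\|_{L^1}$, this proves (iii).
\end{proof}

\section{Vanishing mobility implies pinning}\label{s.speed}

The main result of this section is the following.

\begin{proposition}\label{p.cylinder}
Let $a\in X_+$ and $e\in\Z^3\setminus\{0\}$. Suppose that $\mu(n,a)=0$ for $\mathcal H^1$-a.e.\ $n\in S^2\cap e^\perp$. Given $\tau>0$, for all small $\ep$ there is a subsolution $(S^\ep_t)_{0\leq t\leq\tau}$ of \eqref{e.flow} with
\[
\{\dist(x,\R e)\leq\tfrac14\}\subset S^\ep_t\subset\{\dist(x,\R e)\leq2\}.
\]
\end{proposition}

We deduce it from a general speed bound, which also applies to compact sets.

\subsection{A speed bound}
Let $H$ be either $\R^3$ or $e^\perp$, and let $W_H(b)$ be the orthogonal projection of $W(b)$ onto $H$. By strict convexity of $\sigma^2$, each $p\in\partial W_H$ has a unique outer normal $n(p)\in H$. Put $\mu(p)=\mu(n(p),a)$ on $\partial W_H$, and $\mu(p)=0$ in the interior of $W_H$.

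Let $K\subset H$ be a convex body lying between the centered balls of radii $1/2$ and $2$. Write $|x|_K$ for its gauge. Functions on $H$ are extended to $\R^3$ by orthogonal projection.

\begin{lemma}\label{l.speed}
Let $P:H\setminus\{0\}\to\partial W_H$ be locally Lipschitz and $k:H\setminus\{0\}\to[0,\infty)$ be continuous, both homogeneous of degree zero. Suppose that, for some $\beta>0$,
\[
P\cdot D|x|_K=\sigma(D|x|_K)\ \text{ a.e.},\qquad |x|_K\div P\leq k\ \text{ a.e.},\qquad \mu(P)k\leq\beta .
\]
Let $c=17\beta$ and $\tau=1/(8c)$. Then, for all small $\ep$, there is a subsolution with
\[
\tfrac12K+H^\perp\subset S^\ep_t\subset K+H^\perp\qquad\text{for }0\leq t\leq\tau .
\]
\end{lemma}

Taking $H=\R^3$, $K=W$, $P=x/|x|_K$, $k=2$ and $\beta=8$ gives a bound valid in every medium.

\begin{corollary}\label{c.ball}
There is a $\tau_0>0$ such that, for every $a\in X_+$ and all small $\ep$, there is a subsolution with $\overline B_{1/4}\subset S_t^\ep\subset\overline B_2$ for $0\leq t\leq\tau_0$.
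\end{corollary}

\begin{proof}[Proof of Proposition \ref{p.cylinder}]
Let $H=e^\perp$. If $\mu(n)\geq1/M$, Lemma \ref{l.foliation}(ii) shows that $W$ has exactly one point with normal $n$. By (iii), this point is a Lipschitz function of $n$ on $\{\mu\geq1/M\}$. Hence $\mu(p)=0$ for $\mathcal H^1$-a.e.\ $p\in\partial W_H$.

Fix $R>0$. By upper semicontinuity, there is a continuous, even, positive function $\mu^+\geq\mu$ on $\partial W_H$ with $R\int\mu^+d\mathcal H^1\leq1$. Let $y:\partial W_H\to H$ be the odd map with $dy=\mu^+dp$. It parametrizes a closed convex curve with normal $n(p)$ at $y(p)$. Therefore $x(p)=n(p)+Ry(p)$ parametrizes the boundary of a convex body $K$ between the discs of radii $1$ and $2$, with the same normals. Moreover, $|dx|\geq R\mu^+|dp|$.

Let $P$ be the homogeneous extension of the inverse of $p\mapsto x(p)$. On $\partial K$, the matrix $DP$ annihilates the radial direction and maps the tangent line to itself. Thus $\div P=|dp|/|dx|$ there. Lemma \ref{l.speed} applies with $k=1/(R\mu^+(P))$ and $\beta=1/R$. Take $R$ large.
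\end{proof}

\subsection{Perturbing the coefficient}
The mobility enters the proof of Lemma \ref{l.speed} in the following form.

\begin{lemma}\label{l.shrink}
Let $p_0\in W_H$ and $m>2\mu(p_0)$. There are a continuous $f\geq0$ with mean $1$ and an $s_0>0$ such that $(1-sm)p\in W_H(a-sf^2)$ for all $s\in(0,s_0]$ and all $p\in W_H$ near $p_0$.
\end{lemma}

\begin{proof}
This is clear for interior points. Otherwise let $n=n(p_0)$. Since $\sigma(n)\geq1/2$, Lemma \ref{l.minimax} gives an $f$ with $\int f^2d\nu<m\sigma(n)$ for all $\nu\in\mathcal M(n,a)$. We claim that, for some small $s_0$,
\[
\sigma(q,a-s_0f^2)>(1-s_0m)\,p_0\cdot q\qquad\text{for all unit }q\in H .
\]
If not, there are $s_j\to0$ and unit vectors $q_j$ violating this inequality. Every limit point of $(q_j)$ is a normal at $p_0$, so $q_j\to n$. For $\nu_j\in\mathcal M(q_j,a-s_jf^2)$ we have
\[
\sigma(q_j)-s_j\int f^2d\nu_j\leq\sigma(q_j,a-s_jf^2)\leq(1-s_jm)\sigma(q_j).
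\]
A weak limit of $(\nu_j)$ then contradicts the choice of $f$. The strict inequality persists for $p$ near $p_0$. Smaller values of $s$ follow by taking convex combinations of admissible fields.
\end{proof}

\subsection{Proof of Lemma \ref{l.speed}}
Let $\Omega$ be the interior of $K+H^\perp$. When $H=e^\perp$, we take its quotient by the translation $\ep\lceil1/\ep\rceil e$. Write $b_\ep=b(\cdot/\ep)$ and $\langle q\rangle=(|q|^2+\delta^2)^{1/2}$.

\medskip
\textbf{Step 1: A regularized arrival time.}
Let $\chi:\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,2\tau]$ and to $0$ on $[3\tau,\infty)$. Solve
\begin{equation}\label{e.arrival}
-\div z=\frac{\chi(T)}{\langle DT\rangle},\qquad z=a_\ep\frac{DT}{\langle DT\rangle}+\delta DT,\qquad T\in H^1_0(\Omega).
\end{equation}
The operator is strongly monotone and the right side is bounded, so a solution exists by Schauder's fixed point theorem. It is continuous on $\overline\Omega$, is $C^2$ inside, and satisfies $0\leq T\leq3\tau$.

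Extend $T$ by zero, and let $T^*$ be its upper half-relaxed limit as $\delta\to0$. Multiplying \eqref{e.arrival} by $\langle DT\rangle$ and passing to the limit shows that $T^*-t$ is a subsolution of \eqref{e.flow} at every point where $T^*>0$. Consequently
\[
S^\ep_t=\{T^*\geq t+\tau/2\}
\]
is a subsolution contained in $K+H^\perp$. It remains to prove that $T^*\geq3\tau/2$ on $\frac12K+H^\perp$.

Test \eqref{e.arrival} with $\zeta$ and with $\zeta(3\tau-T)$, for a cutoff $\zeta\geq0$. This shows that $\div z$ and $|DT|+\delta|DT|^2$ are bounded in $L^1_{\rm loc}(\Omega)$, uniformly in $\ep$ and $\delta$. Define
\[
\Psi=\min\Big\{2\tau,\ \frac{1-|x|_K}{c}-\tau\Big\},\qquad\phi=(\Psi-T)_+ .
\]
Then $\phi$ is supported in $\{|x|_K\leq7/8\}$ and bounded in $L^\infty\cap BV$. Also $\Psi=2\tau$ on $\{|x|_K\leq5/8\}$.

\medskip
\textbf{Step 2: Two averaging inequalities.}
Below, $o(1)$ refers to the limit $\delta\to0$ followed by $\ep\to0$. Let $g\geq0$ be smooth on $[0,\infty)$ with $g(0)=0$, and let $\tilde g$ be its primitive vanishing at $0$. By the $BV$ bound, a periodic function of $x/\ep$ integrated against $g(\phi)$ may be replaced by its mean, up to $o(1)$. We claim that
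\begin{equation}\label{e.A}
\int g(\phi)\,z\cdot D\Psi\leq\int g(\phi)\,\sigma(D\Psi)+o(1).
\end{equation}
Indeed, for smooth periodic $v$ and a cutoff $\zeta\geq0$, integration by parts and Step 1 give $\int\zeta g(\phi)z\cdot(Dv)_\ep=O(\ep)$. For a constant vector $q$, it follows that
\[
\int\zeta g(\phi)\,z\cdot q\leq\int\zeta g(\phi)\,(a|q+Dv|)_\ep+o(1).
\]
Optimize over $v$, and approximate $D\Psi$ in $L^2$ by sums of disjointly supported fields $\zeta q$. This proves \eqref{e.A}.

Next, let $\zeta\geq0$ and $Q$ be continuous on $K$, with $Q\in W_H(b)$ on the support of $\zeta$. We claim that
\begin{equation}\label{e.B}
\int\zeta g(\phi)\,b_\ep|DT|\geq\int\zeta g(\phi)\,Q\cdot DT-o(1).
\end{equation}
Given $\eta>0$, a partition of unity yields a smooth field $Z(x,y)$ on $K\times\T^3$ with $\div_yZ=0$ and $|Z|\leq\zeta(x)b(y)+\eta$, such that the projection onto $H$ of its mean $\bar Z(x)$ is within $\eta$ of $\zeta Q$. Evaluating at $y=x/\ep$,
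\[
\int g(\phi)Z\cdot DT=\int g(\phi)Z\cdot D\Psi+\int\tilde g(\phi)\div_xZ .
\]
On the right we may replace $Z$ by $\bar Z$, and the component of $\bar Z$ in $H^\perp$ contributes nothing. Undoing the integration by parts and letting $\eta\to0$ proves \eqref{e.B}.

\medskip
\textbf{Step 3: The dissipation estimate.}
Let $\vartheta$ be smooth and nondecreasing, zero near $0$, less than $1$ on $[0,1/2)$, and equal to $1$ on $[1/2,\infty)$. Put $Q=-\vartheta(|x|_K)P$. Then $Q$ is Lipschitz, $Q\cdot D\Psi=\sigma(D\Psi)\leq4/c$, and
\[
-\div Q\leq\tilde k:=\vartheta(|x|_K)\frac{k}{|x|_K}+4\vartheta'(|x|_K),\qquad\mu(Q)\tilde k\leq2\beta .
\]
Since $c>16\beta$, at each point we can choose $m>2\mu(Q)$ with $c/(4m)>\tilde k$. By Lemma \ref{l.shrink} and compactness, there are a finite smooth partition of unity $(\zeta_j)$ on $K$, functions $f_j$ with mean $1$, and constants $m_j,s,\eta_0>0$ such that, on the support of $\zeta_j$,
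\[
(1-sm_j)Q\in W_H(a-sf_j^2),\qquad\lambda_j:=\frac c{4m_j}\geq\tilde k+2\eta_0 .
\]

Let $G(\phi)=e^{M\phi}-1-M\phi$, with $M\geq\max_j\lambda_j^2/s$. Then $G\leq G'/M$ and $\tilde G\leq G/M$. Test \eqref{e.arrival} with $G(\phi)$ and use \eqref{e.A}:
\begin{equation}\label{e.tested}
\int\frac G{\langle DT\rangle}+\int G'a_\ep|DT|\leq\int G'\,Q\cdot D\Psi+o(1).
\end{equation}
On the support of $\zeta_j$, use the inequality $\langle DT\rangle^{-1}\geq2\lambda_j(f_j)_\ep-\lambda_j^2(f_j^2)_\ep\langle DT\rangle$ and the decomposition
\[
G'a-\lambda_j^2Gf_j^2=\Big(G'-\frac{\lambda_j^2}sG\Big)a+\frac{\lambda_j^2}sG\,(a-sf_j^2).
\]
Both coefficients are nonnegative, so \eqref{e.B} applies to each term. Thus \eqref{e.tested} gives
\[
\sum_j\int\zeta_jG\,\big(2\lambda_j-\lambda_j^2m_j\,Q\cdot DT\big)\leq\int Q\cdot D[G(\phi)]+o(1)\leq\int G\tilde k+o(1).
\]
Furthermore,
\[
\int\zeta_jG\,Q\cdot DT=\int\zeta_jG\,\sigma(D\Psi)+\int\tilde G\div(\zeta_jQ)\leq\frac4c\int\zeta_jG+\frac CM\int G,
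\]
with $C$ independent of $M$. By the choice of $\lambda_j$, we obtain $(2\eta_0-C/M)\int G\leq o(1)$. Fixing $M$ large, we conclude that $\int\phi=o(1)$.

\medskip
\textbf{Step 4: A pointwise bound.}
Let $T^\ep\leq T^*$ be a subsequential $L^1_{\rm loc}$ limit of $T$ as $\delta\to0$. Testing \eqref{e.arrival} with $\zeta(l-T)_+$ and passing to the limit gives
\[
\int\zeta\,|D(l-T^\ep)_+|\leq4\int(l-T^\ep)_+|D\zeta|
\]
for every level $l$ and cutoff $\zeta\geq0$. De Giorgi's iteration, with the Sobolev inequality in $BV$, bounds the essential supremum of $(2\tau-T^\ep)_+$ on $\{|x|_K\leq9/16\}$ by a constant times its integral over $\{|x|_K\leq5/8\}$. The constant is independent of $\ep$, and the integral tends to zero by Step 3. Since $T^*$ is upper semicontinuous, the proof is complete. \qed

\section{Vanishing mobility along rational great circles is generic}\label{s.generic}

The following approximation result is the source of the pinning.

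\begin{proposition}\label{p.dense}
Let $a\in X_+$, $e\in\Z^3\setminus\{0\}$ and $M>0$. There are $\tilde a\in X_+$ arbitrarily close to $a$ for which $\mathcal H^1\{n\in S^2\cap e^\perp:\mu(n,\tilde a)\geq1/M\}$ is arbitrarily small.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{t.pinning}]
By Lemma \ref{l.minimax} and Fatou's lemma, $a\mapsto\int_{S^2\cap e^\perp}\mu(n,a)\,d\mathcal H^1$ is upper semicontinuous. By Proposition \ref{p.dense} and Baire's theorem, it vanishes for all $e\in\Z^3\setminus\{0\}$ on a dense $G_\delta$ set. Fix $a$ in this set. By parabolic scaling and translation by $\ep\Z^3$, Proposition \ref{p.cylinder} applies to rational cylinders of any radius and position, on any bounded time interval. Comparison with thin cylinders, applied to $u^\ep$ and $-u^\ep$, proves (i).

In (ii), there are $l,c_0>0$ such that every $x$ near $x_0$ has a unit tangent vector $e_x$ with
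\[
u_0(x+se_x)\geq u_0(x)+c_0s^2\qquad\text{for }|s|\leq l .
\]
By Corollary \ref{c.ball}, there are $r,\tau>0$, independent of $x$, such that $u^\ep\geq u_0(x)$ in $B_r(x\pm le_x)\times[0,\tau]$ for small $\ep$.

Given $\eta>0$, choose a thin finite cylinder of length $2l$, centered at $x$, with rational axis close to $e_x$. We can arrange that its ends lie in these two balls and that $u_0>u_0(x)-\eta$ on it. Inside it, compare $u^\ep$ with the subsolution given by Proposition \ref{p.cylinder} for a thinner coaxial cylinder. This gives $u^\ep\geq u_0(x)-\eta$ in a fixed neighborhood of $x$, for $t\leq\tau$ and small $\ep$. Hence $\liminf_*u^\ep\geq u_0$ near $x_0$ for $t<\tau$. The same argument applies to $-u^\ep$, using a direction of opposite curvature.
\end{proof}

\subsection{A flux estimate}
Fix a primitive $e$. For $n\in S^2\cap e^\perp$ and $q\geq1$, let $m_q(n)$ be the number of points $k$ in the projection of $\Z^3$ onto $e^\perp$ that satisfy $|k\cdot n|\leq1/q$ and $|k|\leq5q$. This projection is a planar lattice, so
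\begin{equation}\label{e.count}
\int_{S^2\cap e^\perp}m_q\,d\mathcal H^1\leq C+\sum_{0<|k|\leq5q}\frac C{q|k|}\leq C(e).
\end{equation}

\begin{lemma}\label{l.flux}
In the setting of Lemma \ref{l.foliation}(ii), suppose that $n\perp e$ and $\Delta\leq q^{-4}$. Let $\Sigma(y,r)$ be the set of points of $B_{r_0/2}(y)$ within distance $r$ of the leaf through $y$. Then
\[
\int_{\Sigma(y,r)}Y\cdot N\,dx\leq Cr\,m_q(n)\,q^{-3}\qquad\text{for all }y\text{ and }r .
\]
\end{lemma}

\begin{proof}
Work in $\R^3/\Z e$, and let $n^\perp$ be a unit vector orthogonal to $n$ and $e$. Let $\zeta$ be a cutoff depending only on $(x-y)\cdot n^\perp$, equal to $1$ on $[-q,q]$, supported in $[-2q,2q]$, and with $|D\zeta|\leq C/q$. Put
\[
\mathcal F(\theta)=\int_{\partial E_\theta}\zeta\,Y\cdot N\,d\mathcal H^2 .
\]
Since $\xi(x+k)=\xi(x)+k\cdot n$, the part of $\operatorname{supp}\zeta$ between the levels $\theta$ and $\theta+1/q$ covers $\T^3$ at most $m=m_q(n)$ times. The coarea formula gives $\int_\theta^{\theta+1/q}\mathcal F\leq m\Delta$. Since $\div Y=0$, for $\theta\leq\theta'\leq\theta+1/q$ we also have
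\[
|\mathcal F(\theta)-\mathcal F(\theta')|\leq Cq^{-1}m\|Y\|_{L^1}\leq Cq^{-1}m\Delta^{1/2}.
\]
Therefore $\mathcal F(\theta)\leq Cmq^{-3}$ for \emph{every} $\theta$. Now parametrize the leaves near $y$ by their height above $y$. By Lemma \ref{l.foliation}(i), this chart is bi-Lipschitz, and $\Sigma(y,r)$ involves an interval of heights of length at most $Cr$. Integration over these heights gives the claim.
\end{proof}

\subsection{Proof of Proposition \ref{p.dense}}
We may assume that $M\geq\|a\|_{C^2}+1$. For a small $w>0$, set
\[
L=w^{0.47},\qquad r=w^{0.54},\qquad h=w^{0.76},\qquad\lambda=w^{2.02},\qquad q^{-4}=w^{3.95}.
\]
We add bumps of amplitude $\lambda$, radius $L$ and thickness $w$, one for each arc of directions of length $h$. Constants may depend on $a$, $e$ and $M$.

\medskip
\textbf{Step 1: The random medium.}
Partition $S^2\cap e^\perp$ into at most $C/h$ arcs $I_i$ of length at most $h$. For each arc, choose a \emph{reference pair} $(n_i,a_i)\in I_i\times X_+$ with
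\[
\|a_i-a\|_\infty\leq2\lambda,\qquad\|a_i\|_{C^2}\leq M,\qquad\mu(n_i,a_i)\geq1/M .
\]
Discard the arcs that have no such pair. Let $N_i$ be the normal field of the reference foliation.

Choose independent uniform points $x_i\in\T^3$. In orthonormal coordinates $(y',y_3)$ centered at $x_i$, let $y_3=Q_i(y')$ be the osculating paraboloid of the reference leaf through $x_i$. Fix a smooth even cutoff $\eta:\R\to[0,1]$, supported in $[-1,1]$ and equal to $1$ near $0$. Define
\[
\chi_i=\eta\Big(\frac{|y'|}L\Big)\,\eta\Big(\frac{y_3-Q_i(y')}w\Big),\qquad\tilde a=a+\lambda\sum_i\chi_i .
\]
Since $L^{5/2}\ll w$, the support of $\chi_i$ lies in $B_{2L}(x_i)$ and within $2w$ of that leaf.

Let $\mathcal O$ be the event that no point belongs to three of the balls $B_{2L}(x_i)$. Its complement has probability at most $Ch^{-3}L^6\to0$. We have $|D^j\chi_i|\leq C_jw^{-j}$, and each support has volume at most $CwL^2$. By interpolation, on $\mathcal O$,
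\[
\|\tilde a-a\|_X\leq C\lambda w^{-2.01}+Ch^{-1}\lambda\,wL^2\,w^{-3.1}\leq Cw^{0.01}.
\]

Fix $n$ with $m_q(n)\leq\log(1/w)$. By \eqref{e.count}, this excludes a set of directions of measure $o(1)$. We will show, uniformly in such $n$, that
\begin{equation}\label{e.probability}
\mathbb P\big(\mathcal O\cap\{\mu(n,\tilde a)\geq1/M\}\big)\leq Cw^{0.01}.
\end{equation}
The proposition then follows from Fubini's theorem. If the arc $I_i$ containing $n$ was discarded, the event is empty, since $(n,\tilde a)$ would be a reference pair. Otherwise, condition on all $x_j$ with $j\neq i$.

\medskip
\textbf{Step 2: One bump has a small effect on the surface tension.}
Let $a_0=\tilde a-\lambda\chi_i$, which does not depend on $x_i$. We may assume that the other balls satisfy the overlap condition. Fix $\nu_0\in\mathcal M(n,a_0)$ and a smooth field $z_0$, admissible for $a_0$, with $n\cdot\int z_0\geq\sigma(n,a_0)-w^4$. Then
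\[
\Delta:=\sigma(n,\tilde a)-n\cdot\!\int z_0\leq\lambda\int\chi_i\,d\nu_0+w^4 .
\]
If $\chi_i(y)\neq0$, Lemma \ref{l.foliation}(i) shows that $x_i$ lies in $B_{2L}(y)$ and within $Cw$ of the reference leaf through $y$. Hence $\mathbb E\chi_i(y)\leq CwL^2$ for every $y$, and $\mathbb E\Delta\leq Cw^{3.96}$. Thus $\Delta\leq q^{-4}$ outside an event of probability $Cw^{0.01}$.

Call a position $x_i$ \emph{bad} if $\mathcal O$ holds, $\mu(n,\tilde a)\geq1/M$, and $\Delta\leq q^{-4}$. For a bad position, let $N$ be the normal field of $(n,\tilde a)$, and let $Y=\tilde aN-z_0$. If there is any bad position, then Lemma \ref{l.foliation}(ii) and (iii) give
\[
\|z_0-a_iN_i\|_{L^1}\leq C\big(q^{-2}+h+\lambda^{1/2}\big)\leq Ch .
\]
The left side does not depend on $x_i$. By Markov's inequality,
\begin{equation}\label{e.local}
\int_{B_{4L}(x_i)}|z_0-a_iN_i|\leq r^4
\end{equation}
outside an event of probability $CL^3h/r^4=Cw^{0.01}$. To prove \eqref{e.probability}, it suffices to show that no bad position satisfies \eqref{e.local}.

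\medskip
\textbf{Step 3: A leaf passes along the bump.}
Suppose that a bad position satisfies \eqref{e.local}. Put
\[
F=m_q(n)q^{-3}\leq w^{2.9625}\log(1/w).
\]
For $y\in B_{3L}(x_i)$, Lemma \ref{l.flux} gives $\int_{B_r(y)}|Y|^2\leq CrF\leq Cr^5$. The fields $\tilde aN$ and $a_iN_i$ are uniformly Lipschitz. Averaging their difference over $B_r(y)$ and using \eqref{e.local}, we find
\[
|N-N_i|\leq Cr\qquad\text{in }B_{3L}(x_i).
\]
By Gronwall's inequality, the leaves of the two foliations through $x_i$ stay within $CrL\ll w$ of each other in $B_{2L}(x_i)$. Therefore $\chi_i$ is supported in the set $\Sigma(x_i,3w)$ associated with $(n,\tilde a)$.

Finally, $Y\cdot N\geq\tilde a-|z_0|\geq\lambda\chi_i$. Lemma \ref{l.flux} yields $\lambda wL^2\leq CwF$. Since $\lambda L^2=w^{2.96}$, this is impossible for small $w$. \qed

\section{Minimal foliations in weak media}\label{s.kam}

We now construct smooth foliations for a set of slopes of positive measure. It is essential that the smallness condition involve only the norm of $X$.

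\subsection{Good slopes and hull functions}
Write $x=(x',x_3)$ and $k=(k',k_3)\in\Z^3$. Call $\alpha\in\R^2$ \emph{$\Gamma$-good} if
\begin{equation}\label{e.good}
\sum_{0<|k|\leq\Lambda}|k'+k_3\alpha|^{-2}\leq\Gamma\Lambda^{1.01}\qquad\text{for all }\Lambda\geq1 .
\end{equation}
Almost every $\alpha$ is $\Gamma$-good for some $\Gamma$. Indeed, almost every $\alpha$ satisfies $|k'+k_3\alpha|\geq1/|k|$ for all but finitely many $k$. If each term in \eqref{e.good} is truncated at $\Lambda^2$, the integral of the sum over a unit square of slopes is at most $C\Lambda\log(2\Lambda)$. The Borel--Cantelli lemma along dyadic $\Lambda$ completes the argument.

We may therefore fix $\omega\in(0,1/4)$ and $\Gamma$ so that
\[
G=\{\alpha_1\in[-\tfrac14,\tfrac14]:(\alpha_1,\omega)\text{ is }\Gamma\text{-good}\}
\]
has positive measure. Set $\ell_*=\R(0,1,\omega)$.

For $\alpha\in G\times\{\omega\}$ and $\delta\in[0,1/4]$, consider functions $U(x',\theta)$ with $U-\theta$ periodic. Define
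\begin{gather*}
\cD=(\partial_1+\alpha_1\partial_\theta,\ \partial_2+\omega\partial_\theta,\ \delta\partial_\theta),\qquad g(q)=\sqrt{1+|q|^2},\\
F(x',u,q)=a(x',u)g(q),\qquad\cE(U)=\int_{\T^3}F(x',U,\cD U).
\end{gather*}
A \emph{hull function} is a smooth critical point of $\cE$ satisfying
\begin{equation}\label{e.hull}
|U_\theta-1|\leq\tfrac12,\qquad|\cD U|\leq1 .
\end{equation}
Its \emph{leaves} $(x',y)\mapsto U(x',\theta+\alpha\cdot x'+\delta y)$ solve the Euler--Lagrange equation of $F$. For $\delta=0$, their graphs foliate $\R^3$ by stationary surfaces.

\begin{proposition}\label{p.kam}
There is an open ball $\mathcal U\subset X_+$ centered at $1$ such that every smooth $a\in\mathcal U$ has a hull function $U_\alpha$ with $\delta=0$, for each $\alpha\in G\times\{\omega\}$. All derivatives of $U_\alpha$ are bounded uniformly in $\alpha$, by constants that may depend on $a$.
\end{proposition}

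\subsection{Stability of hull functions}
Let $\psi$ be periodic, with modulus of continuity $\varpi$. Split it by a smooth frequency cutoff at $\Lambda$, and estimate the low modes by Cauchy--Schwarz and \eqref{e.good}. This gives
\begin{equation}\label{e.fourier}
\osc\psi\leq C\varpi(1/\Lambda)+C\Lambda^{0.505}\|\cD\psi\|_{L^2}.
\end{equation}

Let $U$ be a hull function, and write a competitor as $V=U(x',\theta+\psi)$. Then $\cD V=P+U_\theta\cD\psi$, where $P=\cD U$ and $U_\theta$ are evaluated at $(x',\theta+\psi)$. The leaves form a field of extremals, so the Weierstrass formula gives
\begin{equation}\label{e.weierstrass}
\cE(V)-\cE(U)=\int a(x',V)\big[g(\cD V)-g(P)-Dg(P)\cdot(\cD V-P)\big].
\end{equation}
In particular, the second variation in the direction $U_\theta\psi$ is
\begin{equation}\label{e.jacobi}
\int A\,\cD\psi\cdot\cD\psi,\qquad A=U_\theta^2\,F_{qq}(x',U,\cD U)\geq c_1I,
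\end{equation}
where $c_1>0$ is an absolute constant.

\begin{lemma}\label{l.stability}
Let $U$ be a hull function. Suppose that $|V_\theta|\leq2$, $|\cD V|\leq2$, and $V-U$ vanishes somewhere. Then
\[
\|V-U\|_\infty\leq C(\Gamma)\big(\cE(V)-\cE(U)\big)^{1/3.01}.
\]
\end{lemma}

\begin{proof}
The function $\psi$ is uniformly Lipschitz and vanishes somewhere. By \eqref{e.weierstrass}, $\|\cD\psi\|_{L^2}^2\leq C(\cE(V)-\cE(U))$. Optimize over $\Lambda$ in \eqref{e.fourier}.
\end{proof}

\subsection{The a priori estimate}
The idea is that the average of two nearby leaves is very nearly minimizing. Put $\gamma=1/40$.

\begin{lemma}\label{l.apriori}
If $a$ is smooth and $\|a-1\|_X$ is small enough, depending only on $\Gamma$, then every hull function satisfies
\[
|U_\theta-1|\leq\tfrac14,\qquad|\cD U|\leq\tfrac34,\qquad\|U_\theta\|_{C^\gamma(\T^3)}\leq C(\Gamma).
\]
\end{lemma}

\begin{proof}
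By \eqref{e.hull}, the leaves solve a uniformly elliptic equation, and $U_\theta$ solves its linearization. Since $\|a\|_{C^2}\leq C$, interior estimates give $|\cD^2U|+|\cD U_\theta|\leq C$, uniformly in $\delta$.

For $0<s\leq1$, let $U_\pm=U(x',\theta\pm s)$ and
\[
V_\tau=\tfrac{1+\tau}2U_++\tfrac{1-\tau}2U_-,\qquad e_b(\tau)=\int b(x',V_\tau)\,g(\cD V_\tau),\qquad|\tau|\leq1 .
\]
We have $|\partial_\tau V_\tau|+|\cD\partial_\tau V_\tau|\leq Cs$ and $\partial_\theta V_\tau\geq1/2$. Changing variables from $\theta$ to $V_\tau$ gives
\begin{equation}\label{e.derivatives}
|e_b^{(j)}(\tau)|\leq Cs^j\|b\|_{W^{j,1}}\qquad(j\leq4).
\end{equation}
Since $e_a(\pm1)=\cE(U)$ and $e_a'(\pm1)=0$,
\[
\cE(V_0)-\cE(U)=e_a(0)-\tfrac12\big(e_a(1)+e_a(-1)\big)+\tfrac14\big(e_a'(1)-e_a'(-1)\big).
\]
The linear functional on the right annihilates cubic polynomials. It is therefore bounded by a multiple of the supremum of either the third or the fourth derivative.

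Let $a_s$ be a mollification of $a$ at scale $s$. Then $\|a_s\|_{W^{4,1}}\leq Cs^{-0.9}$ and $\|a-a_s\|_{W^{3,1}}\leq Cs^{0.1}$. Applying \eqref{e.derivatives} to these two pieces gives $\cE(V_0)-\cE(U)\leq Cs^{3.1}$. The function $V_0-U$ has mean zero, and $3.1/3.01>1+\gamma$. Lemma \ref{l.stability} yields
\begin{equation}\label{e.second}
\|U_+-2U+U_-\|_\infty\leq Cs^{1+\gamma}.
\end{equation}
Thus $U_\theta$ is $\gamma$-H\"older in $\theta$. Since $\cD U_\theta$ is bounded, it is $\gamma$-H\"older in all variables.

Next take $V=\theta+U(0)$. By Jensen's inequality, $\cE(V)-\cE(U)\leq C\|a-1\|_\infty$. Hence $\eta:=\osc(U-\theta)\leq C\|a-1\|_\infty^{1/3.01}$. Telescoping dyadic difference quotients and using \eqref{e.second}, we get
\[
|U_\theta-1|\leq C\sum_{j\geq0}\min\{2^{-j\gamma},2^j\eta\}.
\]
Interpolation along leaves gives $|\cD U-(\alpha,\delta)|\leq C\eta^{1/2}$. Both bounds tend to zero with $\eta$, and $|(\alpha,\delta)|<1/2$.
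\end{proof}

\subsection{Proof of Proposition \ref{p.kam}}
Choose $\mathcal U$ so that Lemma \ref{l.apriori} applies.

\medskip
\textbf{Step 1: Existence for $\delta>0$.}
We use the continuity method along $1+\lambda(a-1)$, $0\leq\lambda\leq1$, starting from $U=\theta$. The equation is elliptic on $\T^3$. By \eqref{e.jacobi}, the kernel of its self-adjoint linearization is spanned by $U_\theta>0$. The implicit function theorem therefore solves it for nearby $\lambda$, up to an additive constant. That constant is zero, because the Euler--Lagrange expression is always orthogonal to $U_\theta$. Lemma \ref{l.apriori} preserves \eqref{e.hull}, and elliptic estimates give closedness.

It now suffices to prove bounds in every $C^j$ that are uniform in $\delta$ and $\alpha$. We can then let $\delta\to0$.

\medskip
\textbf{Step 2: Setting up the bootstrap.}
Since $a$ is smooth, interior estimates on leaves bound $\cD^jU$ for every $j\geq1$. Let $\Pi=\Pi_\Lambda$ be a Littlewood--Paley projection in $\theta$ at frequency $\Lambda$, with even kernel $\kappa$. It is understood to annihilate the linear part of $U$. Let $m$ be the supremum of the exponents $m'$ for which $\|\Pi_\Lambda U\|_\infty\leq C\Lambda^{-m'}$ holds uniformly. Then $m\geq1+\gamma$.

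Suppose that $m<\infty$. We write $\lesssim$ for inequalities that hold up to an arbitrarily small positive power of $\Lambda$. Put $J=(U,\cD U)$. Interpolation with the bounds on $\cD^jU$ gives $\|\Pi J\|_\infty\lesssim\Lambda^{-m}$.

Write $F'$ and $F''$ for derivatives of $F$ in $(u,q)$. Testing the equation with $\Pi^2U$ gives $\int F'(J)\cdot\Pi^2J=0$. Split $J=J_0+J_1$ at frequency $\Lambda^{1-\eta}$, with $\eta>0$ arbitrarily small, so that $|J_1|\lesssim\Lambda^{-m}$. Then
\[
F'(J)=F'(J_0)+BJ_1+O(|J_1|^2),\qquad B=F''(J_0).
\]
The $j$th $\theta$-derivative of $F'(J_0)$ is $O(\Lambda^{(1-\eta)j})$, so its contribution decays faster than any power of $\Lambda$. Hence $|\int BJ_1\cdot\Pi^2J_1|\lesssim\Lambda^{-3m}$.

\medskip
\textbf{Step 3: A gain of regularity.}
Since $B$ and $\Pi$ are symmetric,
\[
\int BJ_1\cdot\Pi^2J_1-\int B\,\Pi J\cdot\Pi J=\frac12\int J_1\cdot(B\Pi^2-2\Pi B\Pi+\Pi^2B)J_1 .
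\]
The operator on the right has kernel
\[
\int\kappa(\theta-\vartheta)\,\kappa(\vartheta-\theta')\big(B(\theta)-2B(\vartheta)+B(\theta')\big)\,d\vartheta .
\]
This vanishes for affine $B$, by the symmetry $\vartheta\mapsto\theta+\theta'-\vartheta$. The matrix $B$ is bounded in $C^{1,\gamma'}$ in $\theta$ for every $\gamma'<\gamma$. So the operator has norm $\lesssim\Lambda^{-1-\gamma}$. Replacing $B$ by $F''(J)$ costs a further error $\lesssim\Lambda^{-3m}$. By \eqref{e.jacobi}, the function $\psi=\Pi U/U_\theta$ therefore satisfies
\[
\|\cD\psi\|_{L^2}^2\leq C\int F''(J)\,\Pi J\cdot\Pi J\lesssim\Lambda^{-2m-1-\gamma}.
\]
It vanishes somewhere and has modulus $\varpi(s)\lesssim\Lambda^{-m}(\Lambda s+s^\gamma)$. Apply \eqref{e.fourier} at frequency $\Lambda^{1+\gamma/4}$. Since $1.01(1+\gamma/4)<1+\gamma$, we obtain $\|\Pi U\|_\infty\lesssim\Lambda^{-m-c}$ for an absolute $c>0$. This contradicts the definition of $m$.

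Thus $m=\infty$. By interpolation, all mixed derivatives $\cD^j\partial_\theta^lU$ of positive order are uniformly bounded. \qed

\section{Moving barriers and the failure of homogenization}\label{s.motion}

\subsection{A translating barrier}
We work at $\ep=1$. The upward normal velocity prescribed for a graph $x_3=u(x',t)$ is
\[
\mathcal N[u]=\div F_q(x',u,Du)-F_u(x',u,Du).
\]
If $u_t\leq g(Du)\mathcal N[u]$, then the region above the graph is a supersolution.

\begin{lemma}\label{l.barrier}
There is a $c_*>0$ with the following property. For every smooth $a\in\mathcal U$ and $R\geq R_0(a)$, there is a continuous function $\underline u$ on $\{|x_1|<2R\}\times[0,\infty)$ such that the region above its graph is a supersolution and
\[
\big|\underline u(x',t)-\omega x_2-c_*t/R+5R\big|\leq3R .
\]
\end{lemma}

\begin{proof}
We bend each foliation slightly, and join the pieces along convex creases that skip the slopes outside $G$. Set
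\[
c=\frac{|G|}{20R},\qquad L=c^{-0.45},\qquad h=cL=c^{0.55}.
\]

\textbf{Step 1: One piece.}
Fix $\alpha\in G\times\{\omega\}$ and $U=U_\alpha$. Let $A$ be as in \eqref{e.jacobi}, now regarded as a $2\times2$ matrix. For every smooth $f$ with mean zero, the equation $\cD\cdot(A\cD\chi)=f$ has a smooth periodic solution, with bounds uniform in $\alpha$; see \cite{Moser2}. Indeed, by \eqref{e.good}, such an $f$ is $\cD\cdot$ of a smooth field. Differentiating the elliptically regularized equation and using energy estimates bounds $\cD\chi$ in every $H^j$. Then \eqref{e.good} bounds $\chi$, normalized to have mean zero.

Choose $\chi_1$ and $\chi_2$ so that
\begin{gather*}
\cD\cdot\big(A(e_1+\cD\chi_1)\big)=0,\\
\cD\cdot(A\cD\chi_2)+\cD\cdot(\chi_1Ae_1)+e_1\cdot A(e_1+\cD\chi_1)=\bar A,
\end{gather*}
where $\bar A=\int A(e_1+\cD\chi_1)\cdot(e_1+\cD\chi_1)\geq c_1$. For $|x_1-X|\leq L$, with constants $X$ and $b$, define
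\begin{gather*}
\Theta=\alpha\cdot x'+\tfrac c2(x_1-X)^2+\tfrac14c_1ct+b,\\
u=U\big(x',\ \Theta+c(x_1-X)\chi_1(x',\Theta)+c\chi_2(x',\Theta)\big).
\end{gather*}
Write $u=U(x',\alpha\cdot x'+\psi)$. Then $|D\psi|+|D^2\psi|=O(h)$. As in \eqref{e.weierstrass}, the Lagrangian in terms of $\psi$ is $\frac12AD\psi\cdot D\psi$, plus a null Lagrangian, plus smooth terms of third order in $D\psi$. Consequently,
\[
U_\theta\,\mathcal N[u]=\div\big(A(x',\Theta)D\psi\big)+O(h^2)=c\bar A+O(h^2),
\]
where the second equality uses the two corrector equations. On the other hand, $0\leq U_\theta u_t\leq\frac9{16}c_1c\,(1+O(h))$. Since $h^2=o(c)$, we get $u_t\leq g(Du)\mathcal N[u]$ for large $R$.

\medskip
\textbf{Step 2: Joining the pieces.}
Normalize $U_\alpha(0)=0$. The functional $\cE$ is Lipschitz in $\alpha$ on functions with bounded derivatives, and each $U_\alpha$ is a minimizer by \eqref{e.weierstrass}. Lemma \ref{l.stability} therefore gives
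\begin{equation}\label{e.holder}
\|U_\alpha-U_{\alpha'}\|_\infty\leq C|\alpha-\alpha'|^{0.3}.
\end{equation}
Let $\alpha_1^0<\dots<\alpha_1^I$ be a maximal $2h$-separated subset of $G$. Then $I+1\geq|G|/(4h)$, so $IL\geq5R-L>4R$. Put $X_i=-2R+iL$. Let $u_i$ be the piece with slope $(\alpha_1^i,\omega)$ and center $X_i$.

Choose the constants $b_i$ so that $\Theta_i=\Theta_{i+1}$ at $x_1=X_i+L/2$. With $d_i=\alpha_1^{i+1}-\alpha_1^i\geq2h$, we have
\[
\Theta_{i+1}-\Theta_i=(d_i-h)(x_1-X_i-L/2).
\]
At $x_1=X_{i+1}$, \eqref{e.hull} and \eqref{e.holder} give
\[
u_{i+1}-u_i\geq\tfrac18d_iL-Ch-Cd_i^{0.3}>0,
\]
since $h^{-0.7}=o(L)$. Likewise $u_i>u_{i+1}$ at $x_1=X_i$.

Define $\underline u=\max\{u_i,u_{i+1}\}$ for $X_i\leq x_1\leq X_{i+1}$. This function is continuous and is locally a maximum of pieces from Step 1. The functions $\Theta_i$ agree at the midpoints and satisfy $|\partial_1\Theta_i|\leq1$. Also $u_i-\Theta_i$ is bounded. Adding a common constant to the $b_i$ gives the stated estimate, with $c_*=c_1|G|/80$.
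\end{proof}

\subsection{Proof of Theorem \ref{t.motion}}
For (i), rescale to $\ep=1$ and put $R=r/\ep$. The cylinder of radius $R$ about $\ell_*$ lies in
\[
\{|x_1|\leq R,\ |x_3-\omega x_2|\leq1.1R\}.
\]
The plane-like minimizers $E_\theta$ of Section \ref{s.prelim} have regular stationary boundaries. Intersecting three of them gives, for large $R$, a stationary supersolution that contains a unit neighborhood of the cylinder and lies in $\{|x_1|\leq1.5R,\ x_3-\omega x_2\leq1.5R\}$.

Intersect this set with the region above the graph of $\underline u$. The result is a supersolution in all of $\R^3$. It contains a unit neighborhood of the cylinder at $t=0$, and it is empty for $t\geq10R^2/c_*$. Comparison proves (i), with $C_*=10/c_*$.

For (ii), let $u^\ep_r$ be the solution with datum $g_r=(1-\dist(x,\ell_*)/r)_+$. Let $\mathcal O_j$ be the set of $a\in\mathcal U$ for which there is an $\ep<1/j$ such that
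\[
\sup_{\R^3}u^\ep_r(\cdot,C_*r^2)<1/j\qquad\text{for }r=2^{-j},2^{-j+1},\dots,2^j .
\]
For fixed $\ep$ and $r$, this supremum depends continuously on $a$. That follows from stability and uniqueness, since the translates of $g_r$ are precompact for locally uniform convergence. Hence $\mathcal O_j$ is open. By (i), it contains every smooth element of $\mathcal U$, so it is dense.

For $a\in\bigcap_j\mathcal O_j$, let $\ep_j$ be the corresponding scales. A datum as in the theorem satisfies $0\leq u_0\leq2\|u_0\|_\infty g_{r'}$ for a dyadic $r'\in[2r,4r]$. Comparison completes the proof. \qed

\subsection{Proof of Theorem \ref{t.main} and Corollary \ref{c.main}}
Let $\mathcal G$ be the intersection of the dense $G_\delta$ sets in Theorems \ref{t.pinning} and \ref{t.motion}, and fix $a\in\mathcal G$. Choose lines $\ell_k\to\ell_*$ spanned by integer vectors. Set
\[
u_0^k=(1-\dist(x,\ell_k))_+,\qquad u_0=(1-\dist(x,\ell_*))_+ .
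\]
These functions are bounded in $W^{1,\infty}$, and $u_0^k\to u_0$ locally uniformly.

Suppose that (a) holds. Theorem \ref{t.pinning}(i) gives $\bar u[u_0^k](\cdot,t)=u_0^k$ for all $t$. Theorem \ref{t.motion}(ii) gives $\bar u[u_0](\cdot,t)=0$ for $t\geq16C_*$. This contradicts (b) and proves Theorem \ref{t.main}.

If Corollary \ref{c.main} were false, each $u_0^k$ would be a stationary viscosity solution of $u_t=\bar F(Du,D^2u)$. By stability, so would $u_0$. By uniqueness, $u^\ep$ would then converge to $u_0$ for all time, which contradicts Theorem \ref{t.motion}(ii). \qed

\end{document}
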